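# Affine dimension growth in degree three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb A^n$ be an irreducible variety over $\mathbb Q$ of degree $3$ and dimension $m$ which is not a cylinder over a curve or a surface. We prove that $X$ has $O_{n,\varepsilon}(B^{m-1+\varepsilon})$ integral points of height at most $B$, uniformly in $X$. The exponent $m-1$ is optimal. The main tool is a covering theorem valid in all dimensions and degrees, proved by combining the determinant method with Ramsey's theorem.

## 1. Introduction

For $X\subset\mathbb A^n$ and $B\ge2$ put $X(B)=\{x\in X\cap\mathbb Z^n:|x|\le B\}$ and $N(X,B)=\#X(B)$, where $|\cdot|$ is the sup norm. Define
$$\operatorname{Tr}(X)=\{v\in\mathbb C^n: X+\mathbb Cv=X\},\qquad e(X)=\dim X-\dim\operatorname{Tr}(X).$$
In suitable linear coordinates, $X$ is the product of an affine space and a variety of dimension $e(X)$. For an irreducible hypersurface $f=0$, the number $e(X)+1$ is the least number of linear forms in which $f$ can be written. We call $X$ a *cone* if it is invariant under the dilations about some point.

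Let $X$ be irreducible over $\mathbb Q$, of dimension $m$ and degree $d\ge3$. Affine dimension growth is the estimate
$$N(X,B)\ll_{d,n,\varepsilon}B^{m-1+\varepsilon}.\tag{1}$$
It can fail when $X$ is cylindrical over a curve, that is, when $e(X)=1$.

### Previous results

Pila [Pi] proved (1) with an extra factor $B^{1/d}$. For hypersurfaces with absolutely irreducible leading form, (1) is due to Browning, Heath-Brown and Salberger [BHS] for $d\ge6$, and to Salberger [Sa23] for $d\ge4$. Vermeulen [Ve, Theorem 1.2] proved (1) for $d\ge4$ whenever $e(X)\ge2$. For $d=3$ he obtained
$$N(X,B)\ll_{n,\varepsilon}B^{m-1+\delta+\varepsilon},\qquad \delta=2/\sqrt3-1=0.1547\ldots$$
The papers [BCN, BCK, CDHNV] refine the dependence on $d$ and the factor $B^\varepsilon$ under hypotheses at infinity, with the same $\delta$. Salberger [Sa15] reached $\delta=1/7$ in the setting of projective cubics and absolutely irreducible leading forms. For a fixed polynomial in at least ten variables with nonsingular leading form, the exponent $m-1$ is due to Heath-Brown [HB94].

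A recent preprint of Huang and Liu [HL] presents a proof, of over 160 pages, of the uniform *projective* dimension growth conjecture in degree three over number fields. Over $\mathbb Q$ this is (1) for homogeneous equations. It does not imply (1) for inhomogeneous ones, since homogenizing adds a variable and loses a factor $B$.

### New results

**Theorem 1.** *Let $X\subset\mathbb A^n$ be defined and irreducible over $\mathbb Q$, of degree $3$ and dimension $m$.*

*(a) If $e(X)\ge3$, or if $e(X)=2$ and $X$ is a cone, then*
$$N(X,B)\ll_{n,\varepsilon}B^{m-1+\varepsilon}.$$

*(b) If $e(X)=2$, then $N(X,B)\ll_{n,\varepsilon}B^{m-1+1/7+\varepsilon}$.*

The main new result is (a) for $e(X)\ge3$. In particular, every irreducible cubic polynomial in $n$ variables that cannot be written in three linear forms has $O_{n,\varepsilon}(B^{n-2+\varepsilon})$ integral zeros of height at most $B$. There is no hypothesis on its leading form or singularities. The exponent is optimal, as the cubics $x_1Q_1+x_2Q_2=0$ show.

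Part (b) extends Salberger's exponent $1/7$ to arbitrary behaviour at infinity. Thus Theorem 1 improves every cubic case of Vermeulen's theorem. We do not prove (1) for cubic surfaces other than cones, or for cylinders over them. For $d\ge3$ and $e(X)\ge2$, these are the only cases left.

Part (a) also gives a short, independent proof of the cubic case of [HL] over $\mathbb Q$.

**Corollary 2.** *An irreducible variety $X\subset\mathbb P^n_{\mathbb Q}$ of degree $3$ has $O_{n,\varepsilon}(B^{\dim X+\varepsilon})$ rational points of height at most $B$.*

Our main tool is Theorem 6, which has the following special case. If $X$ is geometrically irreducible, then $X(B)$ lies on $O_{d,n,\varepsilon}(B^{m/d^{1/m}+\varepsilon})$ subvarieties, each of which is a point or has some dimension $r$ and degree less than $d^{r/m}$. For curves this is the Bombieri–Pila theorem, and for surfaces it is a form of Salberger's theorem [Sa23]. It appears to be new for $m\ge3$.

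Finally, Vermeulen [Ve, §1] suggests that $B^\varepsilon$ in his theorem could be replaced by a logarithmic factor. This is false.

**Proposition 3.** *For each $d\ge3$ there is $c>0$ such that, for infinitely many $B$, some absolutely irreducible surface $X\subset\mathbb A^3_{\mathbb Q}$ of degree $d$ with $e(X)=2$ satisfies*
$$N(X,B)\ge B\exp(c\log B/\log\log B).$$

### Method and credit

Functions on a cubic hypersurface vanish at a point to higher order than a dimension count predicts. On a cubic threefold, this lets Heath-Brown's $p$-adic determinant method [HB02] work with moduli $q\approx B^{2/3}$. There are about $q^3\approx B^2$ residue classes, which is exactly the bound we want. We show that, away from lines with short direction vectors, the number of points is essentially bounded by the number of classes. The points on those lines are counted separately.

The use of excess vanishing on cubic surfaces is due to Salberger [Sa15]; see also [Li]. The relevant average order of vanishing is the constant of McKinnon and Roth [MR], and we estimate it with hypertangent divisors in the sense of Pukhlikov [Pu]. Comparing auxiliary varieties for moduli that differ by one prime is Salberger's idea for surfaces [Sa23]. The Ramsey argument is what makes it work here in all dimensions. Lemma 8 is a cubic version of [Ve, Lemma 4.1] and uses the resultant idea found there. The reductions by slicing and projection follow [BHS] and [Ve].

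## 2. Conventions and standard facts

From now on, varieties are closed subsets of $\mathbb A^n(\mathbb C)$, and "irreducible" means geometrically irreducible unless stated otherwise. The degree of a reducible set is the sum of the degrees of its components. The value of $\varepsilon$ may change from line to line. Besides the theorems of Bézout, Bertini and Ramsey, we use the following facts.

**(F1)** If $W$ has dimension at most $r$ and degree $D$, then $N(W,B)\le D(2B+1)^r$. The analogous bound over $\mathbb F_p$ is $Dp^r$. Suppose $X$ is irreducible and defined over $\mathbb Q$, of dimension $m$ and degree $d$. By flatness, the fibres of its closure in $\mathbb P^n_{\mathbb Z}$ have the same dimension and degree. Hence $X\cap\mathbb Z^n$ meets at most $dp^m$ classes modulo $p$.

**(F2)** [BP, Pi] An irreducible curve $C\subset\mathbb A^n$ of degree $D$ satisfies $N(C,B)\ll_{n,D,\varepsilon}B^{1/D+\varepsilon}$.

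**(F3)** [HB02, Theorems 3 and 9] Let $n\in\{3,4\}$. A form in $n$ variables of degree $D\ge2$, irreducible over $\mathbb Q$, has $O_{D,\varepsilon}(V^{n-2+\varepsilon})$ primitive integral zeros with $|v|\le V$. (If it is not absolutely irreducible, apply (F1) to the intersection of two conjugate components.)

**(F4)** Let $Z\subset\mathbb A^n$ be irreducible, of dimension $r$ and degree $D$. The polynomials of degree at most $D$ vanishing on $Z$ cut out $Z$, and their differentials have rank $n-r$ at each smooth point. This is seen from general projections to hypersurfaces, as in [Mu, proof of Theorem 1]. In particular $\operatorname{Sing}Z$ has degree $O_{n,D}(1)$.

The Hilbert function of the projective closure of $Z$ satisfies
$$h(k)=Dk^r/r!+O_{n,D}(k^{r-1})\qquad(k\ge1).$$
The upper bound follows from Chardin's inequality $h(k)\le D\binom{k+r}{r}$ [Ch]. The lower bound follows by projecting birationally to a hypersurface of degree $D$.

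**(F5)** In a constructible family of subsets of $\mathbb C^N$, the Zariski closures of the members have bounded degree. In particular, each member that is not dense lies in a hypersurface of bounded degree, and so misses an integral point of bounded size. By quantifier elimination, this applies to any set defined by a fixed first-order condition in the coefficients of equations of bounded degree.

## 3. Orders of vanishing

Let $Z\subset\mathbb A^n$ be irreducible, of dimension $r\ge1$ and degree $D$. Let $R_k$ be the space of restrictions to $Z$ of polynomials of degree at most $k$, so that $\dim R_k=h(k)$. For a smooth point $x\in Z$ put
$$\sigma(k)=\sum_{j=1}^kj\,\bigl(h(j)-h(j-1)\bigr),\qquad w(k,x)=\sum_{j\ge1}\dim\{g\in R_k:\operatorname{ord}_xg\ge j\}.$$
Then $R_k$ has a basis of monomials whose degrees sum to $\sigma(k)$. The orders at $x$ of the elements of any basis sum to at most $w(k,x)$, with equality for a basis adapted to the filtration by order. These quantities are unchanged by affine changes of coordinates, or by replacing $\mathbb A^n$ with the affine span of $Z$.

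Define $\tau(Z)$ to be the smallest of the following numbers that applies.

1. $D^{-1/r}$, always.
2. $2r/(2r+3)$, if $Z$ is a cubic hypersurface in its span.
3. $r/(r+1)$, if $D=2$.
4. $1/2$, if $Z$ is a cubic surface with three-dimensional span and is a cone.

**Lemma 4.** *Given $n,D_0$ and $\eta>0$, there is an integer $k=k(n,D_0,\eta)\ge D_0$ such that*
$$\sigma(k)\le(\tau(Z)+\eta)\,w(k,x)$$
*for every irreducible $Z\subset\mathbb A^n$ of positive dimension and degree at most $D_0$, and every smooth point $x\in Z$.*

*Proof.* Put $\Lambda=Dk^{r+1}/(r+1)!$. Implied constants depend only on $n$ and $D_0$. By (F4),
$$\sigma(k)=kh(k)-\sum_{j<k}h(j)=r\Lambda+O(k^r).$$
It therefore suffices to prove $w(k,x)\ge(r/\tau)\Lambda-O(k^r)$ for each applicable value $\tau$ in the list.

*Case 1.* Vanishing to order $j$ imposes at most $\binom{j+r-1}{r}$ conditions. Hence
$$w(k,x)\ge\sum_{1\le j\le D^{1/r}k}\left(h(k)-\binom{j+r-1}{r}\right)=rD^{1/r}\Lambda+O(k^r).$$

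*Case 2.* Choose coordinates $y_1,\dots,y_r,z$ on the span, centred at $x$, in which $Z$ has equation
$$z+Q(y,z)+C(y,z)=0,$$
with $Q,C$ homogeneous of degrees $2,3$. Put $Q_0=Q(y,0)$ and $C_0=C(y,0)$. They are not both zero, because the equation is irreducible.

Let $S=\mathbb C[u,y,z,\xi]$, where $\xi$ has degree $2$ and the other variables have degree $1$. The homogeneous coordinate ring of the closure of $Z$ is $S/(g_1,g_2)$, where
$$g_1=uz+Q-\xi,\qquad g_2=u\xi+C.$$
Setting $u=1$ identifies its degree $k$ part with $R_k$.

Give $u,y_i,z,\xi$ the weights $0,1,2,3$. On $Z$ we have $z=-Q-C$ and $\xi=-C$. So a monomial of weight $j$ vanishes at $x$ to order at least $j$.

The parts of lowest weight of $g_1,g_2$ are
$$g_1^*=uz+Q_0,\qquad g_2^*=u\xi+C_0.$$
These are coprime. Indeed, if $Q_0\ne0$ then $g_1^*$ is irreducible and involves $z$, while $g_2^*$ does not involve $z$. If $C_0\ne0$, argue in the same way with $g_2^*$ and $\xi$. Hence $G=S/(g_1^*,g_2^*)$, graded by degree and weight, has Hilbert series
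$$H(s,t)=\frac{(1-s^2t^2)(1-s^3t^3)}{(1-s)(1-st)^r(1-st^2)(1-s^2t^3)}.$$
Note that $H(s,1)=(1-s^3)/(1-s)^{r+2}=\sum h(k)s^k$.

Choose monomials forming a basis of the degree $k$ part of $G$. Modulo $(g_1,g_2)$, any monomial of degree $k$ is a combination of chosen monomials and of monomials of degree $k$ and larger weight. Weights in degree $k$ are at most $2k$. By descending induction on the weight, the chosen monomials span $R_k$. There are $h(k)$ of them, so they form a basis.

Thus $w(k,x)$ is at least the sum of their weights, which is the coefficient of $s^k$ in
$$\frac{\partial H}{\partial t}(s,1)=H(s,1)\left(\frac{(r+2)s}{1-s}+\frac{s^2}{1-s^2}-\frac{3s^3}{1-s^3}\right).$$
The coefficient of $s^k$ in $H(s,1)s^a/(1-s^a)$ is $\sum_{1\le i\le k/a}h(k-ai)=\Lambda/a+O(k^r)$. We obtain
$$w(k,x)\ge\left(r+2+\tfrac12-1\right)\Lambda-O(k^r)=\left(r+\tfrac32\right)\Lambda-O(k^r).$$

*Case 3.* Here $Z$ is a quadric hypersurface in its span. Repeat Case 2 without $\xi$ and with the single relation $uz+Q$. The Hilbert series is
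$$\frac{1-s^2t^2}{(1-s)(1-st)^r(1-st^2)},$$
which gives $w(k,x)\ge(r+1)\Lambda-O(k^r)$.

*Case 4.* Centre the coordinates $y=(y_1,y_2,y_3)$ at the vertex, so that $Z$ is defined by a cubic form $F(y)$. Put $S=\mathbb C[y]/(F)$. Choose a linear form $\lambda$ with $\lambda(x)=1$, and put $z=1-\lambda(y)$. Then $R_k=\bigoplus_{j=0}^kz^{k-j}S_j$.

For $j\ge1$ the space $S_j$ has dimension $3j$. It has a basis vanishing to orders at least $0,1,\dots,3j-1$ at the smooth point $[x]$ of the plane curve $F=0$, and hence at $x\in Z$. Therefore
$$w(k,x)\ge\sum_{j=1}^k\left(3j(k-j)+\binom{3j}{2}\right)=2k^3+O(k^2)=4\Lambda+O(k^2).\qquad\square$$

Call a subset $T\subset Z$ *$k$-dense* if every polynomial of degree at most $k$ vanishing on $T$ vanishes on $Z$.

**Lemma 5.** *Let $Z\subset\mathbb A^n$ be irreducible, of dimension $r\ge1$ and degree at most $k$. Suppose that $Z(B)$ is $k$-dense and that $x\in Z(B)$ is a smooth point. Then there is an integer $J$ with $0<|J|\le B^{c(n,k)}$ and the following property. If $q$ is squarefree and coprime to $J$, and $\{x'\in Z(B):x'\equiv x\bmod q\}$ is $k$-dense, then*
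$$q^{w(k,x)}\le h(k)!\,B^{\sigma(k)}.$$

*Proof.* By density, the polynomials of degree at most $k$ vanishing on $Z$ are the solutions of a linear system with integer coefficients of size at most $B^k$. By Cramer's rule, this space has a basis of integer polynomials with coefficients of size $B^{O_{n,k}(1)}$.

By (F4), after permuting the coordinates, the basis contains $g_1,\dots,g_{n-r}$ with
$$J=\det\left(\frac{\partial g_i}{\partial x_{r+j}}(x)\right)_{1\le i,j\le n-r}\ne0.$$
This integer has the required size. The $g_i$ define a smooth variety of dimension $r$ near $x$, so they define $Z$ there.

The formal implicit function theorem parametrizes $Z$ at $x$ as $x+(t,\phi(t))$, where $\phi\in\mathbb Z[1/J][[t_1,\dots,t_r]]^{n-r}$ and $\phi(0)=0$. For a polynomial $P$, the order $\operatorname{ord}_x(P|_Z)$ is the order of the series $P(x+(t,\phi(t)))$.

Let $p\nmid J$. By uniqueness in Hensel's lemma, each integral point $x'\in Z$ with $x'\equiv x\bmod p$ equals $x+(t,\phi(t))$ in $\mathbb Z_p^n$, for some $t\in p\mathbb Z^r$. So if $P$ has integer coefficients and order at least $j$, then $p^j\mid P(x')$.

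Put $h=h(k)$, and let $M_1,\dots,M_h$ be a monomial basis of $R_k$ with degree sum $\sigma(k)$. The conditions $\operatorname{ord}_x\ge j$ on their span are linear equations with rational coefficients. They cut out saturated sublattices of $\bigoplus\mathbb ZM_i$, whose ranks are the dimensions in the definition of $w(k,x)$. This lattice therefore has a basis $P_1,\dots,P_h$ with $\sum\operatorname{ord}_xP_i=w(k,x)$.

By density there are $x^{(1)},\dots,x^{(h)}\in Z(B)$, all congruent to $x$ modulo $q$, with $\Delta=\det(M_i(x^{(j)}))\ne0$. We have $|\Delta|\le h!B^{\sigma(k)}$. On the other hand, $\Delta=\pm\det(P_i(x^{(j)}))$ is divisible by $q^{w(k,x)}$. $\square$

## 4. The covering theorem

**Theorem 6.** *Let $X\subset\mathbb A^n$ be irreducible and defined over $\mathbb Q$, of dimension $m\ge1$ and degree $d$. Let $0<\theta\le1$. Then $X(B)$ is a union of $O_{n,d,\theta,\varepsilon}(B^{m\theta+\varepsilon})$ sets $T$ with the following property. If $\#T\ge2$, then*

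- *$T$ lies in one residue class modulo some integer $q\ge B^\theta$, and*
- *$T$ lies on an irreducible subvariety $Z\subset X$ with $\tau(Z)>\theta$.*

The difficulty is that an auxiliary variety constructed from a class modulo $q$ may be singular modulo $q$. Then Lemma 5 cannot be applied to it with the same modulus. We will find a single variety through $x$ that arises from many moduli, and only afterwards choose the modulus.

*Proof.* Put $\eta=\varepsilon/(m(m+4))$ and $\nu=\lceil\theta/\eta\rceil+2$, so that
$$\theta+2\eta\le\nu\eta\le\theta+3\eta.$$
Let $M$ be a constant, to be chosen in Step 2 in terms of $n,d,\theta,\varepsilon$. We may assume that $B$ is large in terms of these parameters, since otherwise singletons suffice. Fix a set $\mathcal P$ of $M$ primes in $[B^\eta,2B^\eta]$. For $A\subset\mathcal P$ put
$$q_A=\prod_{p\in A}p,\qquad T_A(Z,x)=\{x'\in Z(B):x'\equiv x\bmod q_A\}.$$

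**Step 1: families of subvarieties.** Let $x\in X(B)$ and $\#A=\nu+j$, where $0\le j\le m+1$. We construct a finite family $\mathcal F_A(x)$ of irreducible subvarieties of $X$, depending only on $A$ and on $x\bmod q_A$. The degrees of its members will sum to at most a constant $D_j$. We write $k_j=k(n,D_j,\eta)$, as in Lemma 4.

If $\#A=\nu$, put $\mathcal F_A(x)=\{X\}$ and $D_0=d$. If $\#A=\nu+j+1$, put
$$\mathcal G=\bigcup_{p\in A}\mathcal F_{A\setminus\{p\}}(x).$$
Let $\mathcal F_A(x)$ consist of the irreducible components of each of the following sets.

(i) $Z\cap Z'$, for $Z,Z'\in\mathcal G$. We allow $Z=Z'$, so $\mathcal G\subset\mathcal F_A(x)$.

(ii) $\operatorname{Sing}Z$, for $Z\in\mathcal G$.

(iii) $Z\cap\{g=0\}$, for each $Z\in\mathcal G$ in which $T_A(Z,x)$ is not $k_j$-dense. Here $g$ is one polynomial of degree at most $k_j$ that vanishes on $T_A(Z,x)$ but not on $Z$. We choose it to depend only on $Z$, $A$ and $x\bmod q_A$.

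The degrees of the members of $\mathcal G$ sum to at most $(\nu+j+1)D_j$. So Bézout's theorem and (F4) give a suitable $D_{j+1}$. The constants $D_j$ and $k_j$ depend on neither $M$ nor $B$.

**Step 2: Ramsey's theorem.** With $c$ as in Lemma 5, fix an integer
$$L\ge\nu+m+1+\eta^{-1}\max_jc(n,k_j).$$
Fix $x\in X(B)$. Colour each $A\subset\mathcal P$ with $\nu\le\#A\le\nu+m+1$ by
$$\rho(A)=\min\{\dim Z:x\in Z\in\mathcal F_A(x)\}\in\{0,\dots,m\}.$$
Apply Ramsey's theorem successively to subsets of sizes $\nu,\dots,\nu+m+1$. If $M$ is large enough in terms of $L,\nu,m$, we obtain $\mathcal P'\subset\mathcal P$ of size $L$ such that, for each $j$, all its subsets of size $\nu+j$ have the same colour $r_j$. The set $\mathcal P'$ depends on $x$, but $M$ does not.

By (i) we have $m\ge r_0\ge\dots\ge r_{m+1}\ge0$. Hence $r_j=r_{j+1}$ for some $j\le m$. Call this common value $r$.

**Step 3: one variety for all moduli.** Suppose $r\ge1$. For each $A'\subset\mathcal P'$ of size $\nu+j$, choose $Z_{A'}\in\mathcal F_{A'}(x)$ of dimension $r$ containing $x$.

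Let $A',A''$ be two such sets whose union has size $\nu+j+1$. If $Z_{A'}\ne Z_{A''}$, their intersection contains $x$ and has dimension less than $r$. Then (i) gives $\rho(A'\cup A'')<r$, a contradiction. Any two subsets of the same size are connected by exchanges of one element. Therefore all the $Z_{A'}$ equal a single variety $Z$, of degree at most $D_j$.

Now let $A\subset\mathcal P'$ be any subset of size $\nu+j+1$. Then $Z$ belongs to the corresponding $\mathcal G$, and $\rho(A)=r$. By (ii), $x$ is a smooth point of $Z$. By (iii), and because $x\in T_A(Z,x)$, the set $T_A(Z,x)$ is $k_j$-dense in $Z$.

Lemma 5 thus applies to $Z$, $x$ and $k_j$. Its integer $J$ does not depend on $A$, and has at most $c(n,k_j)/\eta$ prime factors in $\mathcal P$. By the choice of $L$, we may choose $A$ with $q_A$ coprime to $J$. Writing $w=w(k_j,x)\ge1$, Lemmas 4 and 5 give
$$B^{(\theta+2\eta)w}\le q_A^{\,w}\le h(k_j)!\,B^{(\tau(Z)+\eta)w}.$$
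Since $h(k_j)$ is bounded and $B$ is large, this forces $\tau(Z)>\theta$.

**Step 4: counting.** We have shown that each $x\in X(B)$ lies in a set $T_A(Z,x)$ with $Z\in\mathcal F_A(x)$, where either $Z$ is a point (if $r=0$) or $\tau(Z)>\theta$. Also $q_A\ge B^\theta$.

There are at most $2^M$ choices of $A$. By (F1), the number of classes modulo $q_A$ meeting $X(B)$ is at most
$$\prod_{p\in A}dp^m\ll B^{m\eta(\nu+m+1)}\le B^{m\theta+\varepsilon}.$$
For each class there are $O(1)$ choices of $Z$. $\square$

## 5. Slices and lines

In this section and the next, $X\subset\mathbb A^n$ is defined by an absolutely irreducible cubic $f\in\mathbb Z[x_1,\dots,x_n]$ with leading form $f_3$. We write $D_vf$ for the derivative in direction $v$. Then $v\in\operatorname{Tr}(X)$ if and only if $D_vf=0$, because a polynomial of degree at most $2$ vanishing on $X$ is zero.

**Lemma 7.** *Let $n\ge4$. There is $a\in\mathbb Z^{n-1}$ with $|a|\ll_n1$ such that the following holds for all but $O_n(1)$ integers $b$. The polynomial $f(y,a\cdot y+b)$ is an absolutely irreducible cubic, and its zero set $X_b\subset\mathbb A^{n-1}$ satisfies:*

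- *if $\operatorname{Tr}(X)\ne0$, then $X$ is affinely isomorphic to $X_b\times\mathbb A^1$;*
- *if $\operatorname{Tr}(X)=0$, then $\operatorname{Tr}(X_b)=0$.*

*Proof.* First let $(a,b)\in\mathbb C^n$ be general, and let $H$ be the corresponding hyperplane. By Bertini's theorem, $f|_H$ is an irreducible cubic. If $0\ne v\in\operatorname{Tr}(X)$, then $H$ is transverse to $v$, so $X\cong(X\cap H)\times\mathbb A^1$.

Suppose instead that $\operatorname{Tr}(X)=0$. If $f|_H$ is an irreducible cubic and $0\ne v\in\operatorname{Tr}(X\cap H)$, then $D_vf$ vanishes on $H$. But $D_vf$ is nonzero and has degree at most $2$. So each $[v]\in\mathbb P^{n-1}$ arises from at most two hyperplanes. These hyperplanes form a family of dimension at most $n-1$, and a general $H$ is not among them.

By (F5), the bad pairs satisfy a nontrivial equation $\Phi(a,b)=0$ of degree $O_n(1)$. Choose a bounded integral $a$ for which $\Phi(a,\cdot)$ is not identically zero. $\square$

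Assume for the rest of this section that $n\ge3$ and $\operatorname{Tr}(X)=0$. For $v\ne0$ put
$$\Sigma_v=\{x:x+\mathbb Cv\subset X\}.$$
This is a proper closed subset of $X$ of degree $O_n(1)$. Each of its irreducible components is invariant under $\mathbb Cv$. It is empty unless $f_3(v)=0$. A line with primitive direction $v\in\mathbb Z^n$, where $|v|\le2B$, contains $O(B/|v|)$ integral points of height at most $B$.

Suppose that a linear form $\ell$ divides $f_3$. In linear coordinates $(s,y)$ with $s=\ell$ and $y\in\mathbb A^{n-1}$, we can write
$$f=A_2(s,y)+A_1(s,y)+A_0(s),$$
where $A_i$ is homogeneous of degree $i$ in $y$ and has degree at most $3-i$ in $s$. Put $A=A_2$ if $A_2\ne0$, and $A=A_1$ otherwise. Then $A\ne0$, because $\operatorname{Tr}(X)=0$. Taking the top coefficient of $f$ along a line gives:
$$\text{if }X\cap\{s=c\}\text{ contains a line with direction }(0,y),\text{ then }A(c,y)=0.\tag{2}$$

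Call a line in $X$ *rich* if it contains at least two points of $X(B)$.

**Lemma 8.** *If $n=3$ and $\operatorname{Tr}(X)=0$, then $O_\varepsilon(B^{1+\varepsilon})$ points of $X(B)$ lie on rich lines.*

*Proof.* If $X(B)$ is not $3$-dense, it lies on a curve of degree at most $9$, and (F1) applies. Otherwise Cramer's rule lets us assume that $f$ has coefficients of size $B^{O(1)}$. By Gelfond's inequality, all the integral factors of polynomials below then have coefficients of size $B^{O(1)}$ as well.

A rich line has a primitive direction $v$ with $|v|\le2B$, and $X$ contains $O(1)$ lines in each direction. By dyadic summation it suffices to show that, for $1\le V\le2B$, there are $O(VB^\varepsilon)$ rich lines with $|v|\le V$.

Factor $f_3$ over $\mathbb Q$. Directions on a nonlinear factor are covered by (F3). So consider the directions on a primitive linear factor $\ell$.

Choose a reduced basis $\omega_2,\omega_3$ of $\mathbb Z^3\cap\ker\ell$, and $\omega_1\in\mathbb Z^3$ with $\ell(\omega_1)=1$, all of size $B^{O(1)}$. Use the coordinates $(s,y_1,y_2)$ given by this basis of $\mathbb Z^3$. Each line under consideration lies in a plane $s=c$ with $c\in\mathbb Z$. Its direction is $(0,a,b)$ with $\gcd(a,b)=1$, and $|a|,|b|\ll V$ because the basis is reduced. By (2) we have $A(c,a,b)=0$. Each plane contains at most three lines of $X$. So it is enough to bound either the number of $c$ or the number of $(a,b)$.

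*Case $A=A_2$.* Write $A=R(y)\,(sP(y)+Q(y))$ with integral forms $R,P,Q$, where $P,Q$ have no common nonconstant factor. There are $O(1)$ directions with $R(a,b)=0$. For the others,
$$cP(a,b)+Q(a,b)=0.$$
If $P,Q$ are constants, this allows at most one $c$. Otherwise $P,Q$ are nonzero forms of the same positive degree. Their resultant $\Delta$ is nonzero and of size $B^{O(1)}$. Since $a,b$ are coprime, $|P(a,b)|=\gcd(P(a,b),Q(a,b))$ divides $\Delta$. Thus $P(a,b)$ takes $O(B^\varepsilon)$ values. By (F1), each value arises from $O(V)$ pairs $(a,b)$.

*Case $A=A_1$.* Write $A=R(s)\,(P(s)y_1+Q(s)y_2)$ with $R,P,Q\in\mathbb Z[s]$, where $P,Q$ are coprime over $\mathbb Q$. There are $O(1)$ roots $c$ of $R$. For the other $c$,
$$(P(c),Q(c))=\lambda(b,-a)\quad\text{for some }\lambda\in\mathbb Z.$$
If $P,Q$ are constants, this determines the direction. Otherwise assume by symmetry that $P$ is nonconstant. The ideal $(P,Q)\subset\mathbb Z[s]$ contains a nonzero integer $\Delta$ of size $B^{O(1)}$, namely the resultant. So $\lambda\mid\Delta$. There are $O(VB^\varepsilon)$ pairs $(\lambda,b)$, and each gives at most two solutions $c$ of $P(c)=\lambda b$. $\square$

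## 6. Cubic surfaces and threefolds

**Proposition 9.** *If $n=3$ and $\operatorname{Tr}(X)=0$, then $N(X,B)\ll_\varepsilon B^{8/7+\varepsilon}$. If moreover $X$ is a cone, then $N(X,B)\ll_\varepsilon B^{1+\varepsilon}$.*

*Proof.* Apply Theorem 6 with $\theta=\tau(X)$, which is $1/2$ for a cone and $4/7$ otherwise. Curves of degree at least $2$ have $\tau\le1/2$. So each set $T$ with $\#T\ge2$ lies on a line, and that line is rich. Lemma 8 gives $N(X,B)\ll B^{2\theta+\varepsilon}+B^{1+\varepsilon}$. $\square$

**Lemma 10.** *Let $n=4$ and $\operatorname{Tr}(X)=0$. There are $O_\varepsilon(V^{2+\varepsilon})$ primitive $v\in\mathbb Z^4$ with $|v|\le V$ for which $\Sigma_v$ has a two-dimensional component that is not a plane.*

*Proof.* By (F3) it suffices to treat the $v$ lying on a given linear factor $\ell$ of $f_3$. Use the notation of (2), and write $v=(0,y)$. Let $S$ be a non-planar surface component of $\Sigma_v$.

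Suppose first that $\ell$ is nonconstant on $S$. For infinitely many $c$, the set $S\cap\{s=c\}$ is nonempty, and so contains a line with direction $v$. By (2), $A(s,y)$ vanishes identically in $s$. Since $A\ne0$, this confines $[y]$ to a fixed plane curve of degree at most $2$.

Suppose next that $\ell=c$ on $S$. The section $X\cap\{s=c\}$ is defined by a nonzero polynomial of degree at most $2$. It therefore equals $S$, and is an irreducible quadric. Such a surface is invariant under translation in at most one direction, so $c$ determines $[v]$. Hence the directions arising in this way form a constructible set of dimension at most $1$. By (F5), its closure has bounded degree.

In both cases $v$ lies on a fixed algebraic set in $\mathbb A^4$ of dimension at most $2$ and bounded degree. By (F1) there are $O(V^2)$ such $v$. $\square$

**Proposition 11.** *If $n=4$ and $\operatorname{Tr}(X)=0$, then $N(X,B)\ll_\varepsilon B^{2+\varepsilon}$.*

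*Proof.* Apply Theorem 6 with $\theta=2/3$. We have $\tau(X)=2/3$. Quadric surfaces have $\tau=2/3$, surfaces of higher degree have $\tau\le3^{-1/2}$, and curves other than lines have $\tau\le1/2$. So only lines and planes have $\tau>\theta$.

The singletons contribute $O(B^{2+\varepsilon})$ points. Any other $x\in X(B)$ lies on a line or plane in $X$ together with a second point $x'\in X(B)$, where $x'\equiv x\bmod q$ and $q\ge B^{2/3}$. The line through $x$ and $x'$ lies in $X$. Hence $x\in\Sigma_v$ for a primitive $v\in\mathbb Z^4$ with
$$f_3(v)=0,\qquad |v|\le V_0:=2B^{1/3}.$$
By (F1) there are $O(V_0^3)=O(B)$ such $v$. Each $\Sigma_v$ has $O(1)$ components, and these are lines, planes or non-planar surfaces.

*Lines.* There are $O(B)$ of them in total. They contribute $O(B^2)$ points.

*Planes.* There are also $O(B)$ of these. Slice $X$ as in Lemma 7. The set $X(B)$ is covered by $O(B)$ slices, and the $O(1)$ exceptional ones contribute $O(B^2)$ points by (F1).

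Every other slice $X_b$ is an irreducible cubic surface with $\operatorname{Tr}(X_b)=0$. It contains no plane, so each of our planes meets it in a line or not at all. By Lemma 8, those lines that are rich in $X_b$ contribute $O(B^{1+\varepsilon})$ points in total. Each of the remaining $O(B)$ lines contributes at most one point. Summing over $b$ gives $O(B^{2+\varepsilon})$.

*Non-planar surfaces.* Let $S$ be such a component of $\Sigma_v$, and say $v_1\ne0$. The map
$$\pi(x)=(v_1x_i-v_ix_1)_{i=2,3,4}$$
has kernel $\mathbb Cv$. So $S=\pi^{-1}(C)$ for an irreducible curve $C$ of bounded degree which is not a line. We have $\pi(S(B))\subset C(2B|v|)$, and each fibre contains $O(B/|v|)$ points of $S(B)$. By (F2),
$$N(S,B)\ll(B|v|)^{1/2+\varepsilon}\,\frac{B}{|v|}\ll B^{3/2+\varepsilon}|v|^{-1/2}.$$
By Lemma 10, the directions with $V/2<|v|\le V$ contribute $O(B^{3/2+\varepsilon}V^{3/2})$. Summing over dyadic $V\ll V_0$ gives $O(B^{2+\varepsilon})$. $\square$

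## 7. Proofs of the main results

*Proof of Theorem 1.* If $X$ is not geometrically irreducible, its rational points lie in the intersection of two conjugate components. Then (F1) gives $N(X,B)\ll B^{m-1}$. So assume that $X$ is geometrically irreducible.

**Hypersurfaces.** We use induction on $n$, separately in three classes:

- hypersurfaces with $e(X)\ge3$, starting from Proposition 11 at $n=4$;
- cones with $e(X)=2$, starting from Proposition 9 at $n=3$;
- all hypersurfaces with $e(X)=2$, starting from Proposition 9 at $n=3$.

Put $\delta=0$ for the first two classes and $\delta=1/7$ for the third.

For larger $n$, apply Lemma 7. The non-exceptional slices stay in the same class. Indeed, if $\operatorname{Tr}(X)\ne0$, then $e(X_b)=e(X)$, and $X_b$ is a cone whenever $X$ is. If $\operatorname{Tr}(X)=0$, then we are in the first class with $n\ge5$, and $e(X_b)=n-2\ge3$.

Using (F1) for the $O_n(1)$ exceptional slices, we obtain
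$$N(X,B)\le\sum_{|b|\ll_nB}N(X_b,B)\ll B\cdot B^{n-3+\delta+\varepsilon}+B^{n-2}\ll B^{n-2+\delta+\varepsilon}.$$

**Higher codimension.** Let $n>m+1$, and let $X_\infty\subset\mathbb P^{n-1}$ be the set of points at infinity of $X$. A general linear map $\pi:\mathbb A^n\to\mathbb A^{m+1}$ satisfies $\mathbb P(\ker\pi)\cap X_\infty=\emptyset$ and maps $X$ birationally onto its image. By (F5) we can choose such a $\pi$ with integer entries of size $O_n(1)$.

Then $Y=\pi(X)$ is an irreducible cubic hypersurface over $\mathbb Q$, and it is a cone if $X$ is. The fibres of $\pi|_X$ are finite, so by Bézout they have at most three points. Thus
$$N(X,B)\le3N(Y,O_n(B)).$$
It remains to show that $e(Y)\ge e(X)$.

Let $0\ne v'\in\operatorname{Tr}(Y)$. The line with direction $v'$ through a general point of $Y$ lifts to a curve in $X$ that maps birationally onto it. The centre of projection misses the closure of this curve, so the curve is a line. Its direction $v$ lies in $X_\infty$ and can be scaled so that $\pi(v)=v'$. There are finitely many such $v$, since the projection is finite on $X_\infty$.

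The corresponding closed sets $\{x:x+\mathbb Cv\subset X\}$ cover a dense subset of $X$. So one of them equals $X$, and then $v\in\operatorname{Tr}(X)$. This proves $\operatorname{Tr}(Y)\subset\pi(\operatorname{Tr}(X))$, and hence $e(Y)\ge e(X)$. $\square$

*Proof of Corollary 2.* It suffices to bound $N(\widehat X,B)$, where $\widehat X$ is the affine cone over $X$. As above, we may assume that $\widehat X$ is geometrically irreducible. Its quotient by $\operatorname{Tr}(\widehat X)$ is an irreducible cone which is not linear, so it has dimension at least $2$. Thus $e(\widehat X)\ge2$, and Theorem 1(a) applies with $m=\dim X+1$. $\square$

*Proof of Proposition 3.* Let $M$ be the product of the first $k$ primes, put $B=M^{d-1}$, and let $X$ be the surface
$$xy^{d-1}=M^{d-1}z^{d-1}.$$
The equation is linear in $x$ with coprime coefficients, so it is absolutely irreducible. Its three partial derivatives are linearly independent, so $e(X)=2$.

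Take $a\mid M$, an integer $1\le b\le a$ coprime to $a$, and an integer $1\le t\le B/a$. The points
$$\bigl((Mb/a)^{d-1},\ ta,\ tb\bigr)$$
are distinct and lie in $X(B)$. Therefore
$$N(X,B)\ge B\sum_{a\mid M}\frac{\varphi(a)}{a}=B\prod_{p\mid M}\left(2-\frac1p\right)\ge\left(\frac32\right)^kB.$$
Finally, $k\gg_d\log B/\log\log B$ by Chebyshev's estimates. $\square$
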